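\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rk}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\rank}{\operatorname{rk}}

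\title{Shintani descent for cusp forms and constant field base change for semisimple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a split semisimple group over a global function field. We prove that a cuspidal automorphic representation of $G$ whose Langlands parameter has Zariski dense image has a cuspidal base change along every extension of the constant field, and that Shintani's character identity holds for the corresponding Hecke eigenspaces. The degree, the level and the characteristic are arbitrary. For any elliptic parameter we obtain base change in all degrees prime to a fixed integer. We deduce that every irreducible smooth representation of a split reductive group over $\F_q((t))$ has a base change along every unramified extension. The proof isolates a parameter by one complex of sheaves, over all constant fields at once, and shows that a twist attached to this complex is trivial.
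\end{abstract}

\tableofcontents

\section{Introduction}
Throughout, $q$ is a power of a prime $p$ and $F$ denotes the Frobenius of a variety defined over $\F_q$. We choose a prime $\ell\neq p$ and identify $\Ql$ with $\CC$. Shintani descent relates representations defined using $\F_{q^m}$ to representations defined using $\F_q$. Our aim is to establish such a relation for automorphic forms. We first describe its simplest instance.

\subsection{Shintani descent for permutation representations}
Let $K$ be a connected algebraic group over $\F_q$. By Lang's theorem any $\delta\in K^{F^m}$ can be written as $yF(y)^{-1}$ with $y\in K$. The formula
\[
N_m(\delta)=F^m(y)^{-1}y\in K^F
\]
gives a bijection from $F$-conjugacy classes in $K^{F^m}$ to conjugacy classes in $K^F$, and it preserves the orders of stabilizers. This is the norm map, introduced for $GL_n$ in \cite{Sh}. If $K$ acts on a variety $Z$ over $\F_q$, a count of fixed points gives
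\begin{equation}\label{e:perm}
\tr\big(\delta F\mid \Fun(Z^{F^m})\big)=\tr\big(N_m(\delta)\mid \Fun(Z^F)\big).
\end{equation}
One would like to split (\ref{e:perm}) into identities between direct summands. For unipotent groups, Deshpande \cite{De} shows that Shintani descent can be carried out one $\mathbb L$-packet at a time. His method works with commuting pairs of pure inner forms of powers of $F$, uses one idempotent complex to cut out a packet for all of them, and controls the dependence on $m$ by the rigidity of a twist. We will apply this method to moduli spaces of $G$-bundles.

\subsection{Base change for cusp forms}
Let $X$ be a smooth projective geometrically connected curve over $\F_q$, let $D\neq0$ be an effective divisor and let $U=X\setminus D$. We write $U_n=U\otimes\F_{q^n}$ and $\overline U=U\otimes\overline\F_q$. Let $G$ be a split connected semisimple group, $\hG$ its dual group over $\Ql$ and $\hg$ the Lie algebra of $\hG$. Let $\Bun_D$ be the stack of $G$-bundles on $X$ trivialized along $D$. The connected group $K=\operatorname{Res}_{D/\F_q}G$ acts on it. The cusp forms on $\Bun_D(\F_{q^n})$ form a finite dimensional space $\C_n$. It carries actions of $K^{F^n}$, of $F$, and of the Hecke operators at the closed points of $U_n$.

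A \emph{parameter over $\F_{q^n}$} is a continuous homomorphism $\sigma$ from the Weil group of $U_n$ to $\hG(\Ql)$, defined over a finite extension of $\Q_\ell$, whose image has reductive Zariski closure. Each representation $V$ of $\hG$ then gives a semisimple lisse Weil sheaf $V_\sigma$. We call $\sigma$ \emph{elliptic} if $\hg_\sigma$ has no nonzero invariants, and \emph{geometrically elliptic} if this remains true on $\overline U$. By V.~Lafforgue \cite{LaV}, every system of Hecke eigenvalues in $\C_n$ comes from a parameter.

\begin{defn}
Let $\sigma$ be a parameter over $\F_q$. We denote by $\C_n(\sigma)\subset\C_n$ the Hecke eigenspace whose Satake parameters are given by $\sigma|_{U_n}$. A \emph{form} of $\sigma$ over $\F_{q^n}$ is a parameter $\sigma'$ over $\F_{q^n}$ such that $V_{\sigma'}\cong V_\sigma$ on $\overline U$ for all $V$. We denote by $\C_n[\sigma]$ the sum of the eigenspaces attached to all these forms.
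\end{defn}

Langlands functoriality predicts that $\sigma|_{U_m}$ is automorphic whenever $\sigma$ is. Our main result is the following.

\begin{thm}\label{t:main}
Let $\sigma$ be an elliptic parameter over $\F_q$.\\
(i) If $\sigma$ has Zariski dense image, then for every $m\geq1$ and every $\delta\in K^{F^m}$
\[
\tr\big(\delta F\mid\C_m(\sigma)\big)=\tr\big(N_m(\delta)\mid\C_1(\sigma)\big).
\]
In particular, a cuspidal representation of level $D$ with parameter $\sigma$ has a cuspidal base change of level $D$ along every constant field extension.\\
(ii) If $\sigma$ is geometrically elliptic, then the same identity holds for $\C_m[\sigma]$ and $\C_1[\sigma]$, for all $m$ and $\delta$.\\
(iii) In general there is an integer $\nu\geq1$ such that $\tr(F\mid\C_m(\sigma))=\dim\C_1(\sigma)$ for every $m$ prime to $\nu$. Hence cuspidal base change exists in all these degrees.
\end{thm}

The local consequence needs no hypothesis on the parameter. For an irreducible smooth representation $\pi$ of a reductive group over a local function field, let $\sigma_\pi$ be its semisimple Langlands parameter in the sense of Genestier and Lafforgue \cite{GL}.

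\begin{thm}\label{t:local}
Let $H$ be a split connected reductive group over $L=\F_q((t))$ and let $L'/L$ be a finite unramified extension. For every irreducible smooth representation $\pi$ of $H(L)$ there is an irreducible smooth representation $\pi'$ of $H(L')$ such that $\sigma_{\pi'}$ is the restriction of $\sigma_\pi$ to the Weil group of $L'$.
\end{thm}

The closest earlier work is that of B\"ockle, Feng, Harris, Khare and Thorne \cite{BFHKT}, which builds on Feng's base change modulo $\ell$ \cite{Fe}. They obtain global base change for parameters with dense image, and local base change, along cyclic extensions of sufficiently large prime degree. For constant and unramified extensions, our theorems remove the restriction on the degree, add the global character identity, and reach parameters that are not dense.

For $GL_n$, base change follows from \cite{LaL}. Everywhere unramified forms can also be studied through the geometric Langlands correspondence \cite{GR}. The twisted trace formula over function fields is developed in \cite{LL}, and we do not use it. Constant field base change also occurs as a hypothesis in the work of Sawin and Templier on the Ramanujan conjecture \cite{ST}.

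\begin{rk}
For $m=1$, part (i) says that the character of $\C_1(\sigma)$ is fixed by the twisting operator. Averaging (i) over $\delta$ gives the corresponding statement for everywhere unramified forms. Since $\sigma$ is not assumed to be automorphic, (i) also gives a criterion for descent: if some $F$-stable irreducible representation of $K^{F^m}$ occurs exactly once in $\C_m(\sigma)$, then the left side is a nonzero function of $\delta$, and so $\C_1(\sigma)\neq0$.
\end{rk}

\begin{rk}
We do not treat nonconstant extensions. Nor do we treat cusp forms with nonelliptic parameter, which are expected to be exactly the nontempered ones, so we do not remove the hypothesis in \cite{ST}. In the degrees excluded in (iii), part (ii) produces an automorphic form of $\sigma$, which may differ from $\sigma|_{U_m}$.
\end{rk}

Section \ref{s:prelim} introduces kernels and a trace formula for their cyclic powers. In \S\ref{s:descent} we prove that (\ref{e:perm}) holds for any summand cut out by a suitable kernel. In \S\ref{s:auto} we collect the automorphic input, including a bound on ramification that is uniform in the constant field. In \S\ref{s:isolate} we construct the kernel attached to $\sigma$, and in \S\ref{s:complete} we deduce the two theorems.

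\section{Preliminary constructions}\label{s:prelim}

\subsection{Exponential sums and expansions}
An \emph{exponential sum} is a function $n\mapsto\sum c_\beta\beta^n$ on the positive integers, where $c_\beta\in\CC$ and $\beta$ runs over a finite subset of $\CC^\times$. If it is $O(\eta^n)$, then $c_\beta=0$ for $|\beta|>\eta$, as one sees from the poles of its generating series.

We say that a function of $n$ \emph{has an expansion} if for every $\eta>0$ it differs from some exponential sum by $O(\eta^n)$. The coefficient of $\beta^n$ in that sum is the same for all $\eta<|\beta|$, and we call it the \emph{$\beta$-coefficient} of the function. If all these coefficients vanish, the function is $O(\eta^n)$ for every $\eta>0$.

\subsection{Kernels and pure inner forms}
Until the end of \S\ref{s:descent}, $K$ is any connected algebraic group over $\F_q$ acting on a quasi-projective variety $Z$ over $\F_q$. The group $K\rtimes F^{\Z}$ acts on geometric points of $Z$, and on functions by $(\xi f)(z)=f(\xi^{-1}z)$.

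\begin{defn}
A \emph{kernel} is a $\Z/2$-graded constructible Weil sheaf $\A$ on $Z\times Z$ which is equivariant for the diagonal action of $K$, compatibly with its Weil structure. For a pure inner form $\phi=gF^n$, with $g\in K$ and $n\geq1$, we define an operator on $\Fun(Z^\phi)$ by
\[
(\A_\phi f)(z)=\sum_{z'\in Z^\phi}\str(\phi\mid\A_{(z,z')})\,f(z').
\]
Here $\str$ is the supertrace. We write $\A_n$ for $\A_{F^n}$.
\end{defn}

An element $y\in K\rtimes F^\Z$ intertwines $\A_\phi$ with $\A_{y\phi y^{-1}}$. By Lang's theorem, $\A_{gF^n}$ therefore has the same matrix as $\A_n$ after relabelling the points.

The families $(\A_\phi)_\phi$ form a ring. Sums and negatives come from direct sums and change of parity. The identity comes from the diagonal. Products come from the cohomology sheaves of convolution with compact supports. Rescaling the Weil structure multiplies $\A_n$ by $\beta^n$, for any $\beta\in\CC^\times$.

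\subsection{A trace formula for cyclic powers}\label{s:cyclic}
Fix $\gamma\in K^F$ and let $e$ be its order. Write $x\in\Q$ as $a/b$ in lowest terms with $b>0$, and choose integers $u,v$ with $ua+vb=1$. For $n\geq1$ we have the commuting pair
\begin{equation}\label{e:pair}
\phi_{x,n}=\gamma^aF^{nb},\qquad \xi_{x,n}=\gamma^{-v}F^{nu}.
\end{equation}
Dropping the subscripts, we find
\begin{equation}\label{e:powers}
\xi^a=F^n\phi^{-v},\qquad \xi^b=\gamma^{-1}\phi^u.
\end{equation}
The permutation of $Z^\phi$ induced by $\xi$ is independent of $u,v$, and its order divides $be$. Both $\phi$ and this permutation depend only on $x$ modulo $e\Z$.

The next construction is a form of restriction of scalars. Related constructions appear in \cite{Di} and \cite{Ko}.

\begin{prop}\label{p:cyclic}
Let $\A$ be a kernel and $r\geq1$. There is a finite dimensional $\Z/2$-graded space $H_r(\A)$ with commuting automorphisms $\theta$ and $F$, where $\theta^{re}=1$, having the following property. For $k\in\Z$ and $n\geq1$, put $x=k/r$ and $g=\gcd(k,r)$. Then
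\[
\str\big(\theta^kF^n\mid H_r(\A)\big)=\tr\big((\A_{\phi_{x,n}})^g\,\xi_{x,n}\big).
\]
\end{prop}

\begin{proof}
Let $Z_r\cong Z^r$ be the variety of sequences $(z_i)_{i\in\Z}$ with $z_{i+r}=\gamma^{-1}z_i$. Define the twist $\theta$ by $(\theta z)_i=z_{i-1}$, so that $\theta^r=\gamma$. Equivariance identifies the pullback of $\A$ by $(z_i,z_{i+1})$ with its pullback by $(z_{i+r},z_{i+r+1})$. Let $\mathcal B$ be the tensor product of these pullbacks over $i\in\Z/r$. With the Koszul sign rule, $\theta$ lifts to $\mathcal B$, commutes with $F$, and has $r$-th power $\gamma$. Put $H_r(\A)=H^*_c(Z_r,\mathcal B)$.

Since $\theta$ has finite order, $\theta^kF^n$ is a Frobenius map of $Z_r$, and Grothendieck's trace formula applies to it. Its fixed points are given by $z_{i+k}=F^nz_i$. We have $k=ga$ and $r=gb$. By (\ref{e:pair}) and (\ref{e:powers}), the fixed points are exactly the sequences in $Z^\phi$ with $z_{i+g}=\xi z_i$.

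At such a point, $\theta^kF^n$ permutes the tensor factors of the stalk in $g$ cycles of length $b$, and $(\theta^kF^n)^b=\phi$. The supertrace of a map that permutes tensor factors cyclically is the supertrace of the composite around the cycle. So the local term is $\prod_{i=0}^{g-1}\str(\phi\mid\A_{(z_i,z_{i+1})})$. Summing over $z_0,\dots,z_{g-1}\in Z^\phi$, with $z_g=\xi z_0$, gives the formula.
\end{proof}

\section{Shintani descent for kernels}\label{s:descent}
For a kernel $\A$, let $\V_\phi\subset\Fun(Z^\phi)$ be the sum of the generalized eigenspaces of $\A_\phi$ for the nonzero eigenvalues. We write $\V_n=\V_{F^n}$.

\begin{thm}\label{t:kernel}
Suppose that $\A$ has the following properties.\\
(a) The matrix entries of all the $\A_n$ lie in one number field $E$.\\
(b) There are exponential sums $a_1,\dots,a_s$, none of which vanishes at any $n\geq1$, such that every nonzero eigenvalue of $\A_n$ is one of the $a_i(n)$.\\
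(c) There are $f\in\Z[t]$ with $\nu:=f(0)>0$, and $\epsilon<1$, such that $f(a_i(n))=O(\epsilon^n)$ for all $i$.\\
Let $\delta\in K^{F^m}$, and suppose that $m$ and the order of $N_m(\delta)$ are prime to $\nu$. Then
\[
\tr(\delta F\mid\V_m)=\tr(N_m(\delta)\mid\V_1).
\]
\end{thm}

\subsection{A rigidity lemma}
The following lemma takes the place of the theorem on roots of unity that is used for twists in \cite{De}.

\begin{lem}\label{l:rigid}
Let $\Omega\subset\Q/e\Z$ be the subgroup of elements of order prime to $\nu$. Let $c:\Omega\to\CC$ be invariant under an open subgroup of $\widehat\Z^\times$. Suppose that its restriction to every finite subgroup is a $\Z[1/\nu]$-linear combination of characters. Then $c$ is constant.
\end{lem}

\begin{proof}
After rescaling we may take $e=1$. For $R$ prime to $\nu$, the characters of $\frac1R\Z/\Z$ are $x\mapsto\exp(2\pi iax)$ with $a\in\Z/R$. Let $\mu_R(a)\in\Z[1/\nu]$ be their coefficients in $c$. If $R$ divides $R'$, then $\mu_R(a)$ is the sum of the $\mu_{R'}(a')$ over the lifts $a'$ of $a$.

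Suppose that $R$ does not divide $a$. Choose a prime $l$ with $v_l(a)<v_l(R)$, and note that $l\nmid\nu$. Choose $h\geq v_l(R)$ such that $c$ is invariant under $1+l^h\Z_l$. For $R'=Rl^j$, this group permutes the lifts of $a$ and preserves $\mu_{R'}$. For large $j$ each orbit has $l^{v_l(R')-v_l(a)-h}$ elements. Hence $\mu_R(a)$ is divisible in $\Z[1/\nu]$ by every power of $l$, and so it is zero.
\end{proof}

\subsection{Proof of Theorem \ref{t:kernel}}
Write $\delta=yF(y)^{-1}$ and use \S\ref{s:cyclic} with $\gamma=N_m(\delta)^{-1}$. For $x\in\Omega$ put
\[
T_x(n)=\tr\big(\xi_{x,n}\mid\V_{\phi_{x,n}}\big).
\]
For $n=1$, the pair (\ref{e:pair}) is $(F,\gamma^{-1})$ at $x=0$ and $(\gamma F^m,F)$ at $x=1/m$. Conjugation by $y$ carries the second pair to $(F^m,\delta F)$. So we must prove that $T_{1/m}(1)=T_0(1)$. We will show that $T_x=T_0$ for all $x\in\Omega$.

\emph{Step 1: Galois symmetry.} Let $j\in\widehat\Z^\times$ be congruent to $1$ modulo $e$. Replacing $x$ by $jx$ leaves $\phi$ unchanged and replaces the permutation $\xi$ by $\xi^{1/j}$. By (a), $\V_\phi$ is defined over $E$, and $\xi$ acts on it by an $E$-rational operator of finite order. If $j$ also lies in the image of $\operatorname{Gal}(\overline E/E)$ under the cyclotomic character, then $\xi$ and $\xi^{1/j}$ have the same trace. Thus $T_{jx}=T_x$ for all $j$ in an open subgroup that is independent of $x$.

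\emph{Step 2: integrality.} Let $r$ be prime to $\nu$. For $j\geq1$ choose a kernel $\A^{(j)}$ giving the operators $\nu^j-f(\A_\phi)^j$. Take $x=k/r=a/b$ and $\phi=\phi_{x,n}$. By (b) and (c), the eigenvalues of $\A^{(j)}_\phi$ are $\nu^j+O(\epsilon^{nbj})$ on $\V_\phi$. They are $0$ on the generalized kernel of $\A_\phi$. The operator $\xi$ has finite order and commutes with $\A_\phi$, and $|Z^\phi|=O(q^{nb\dim Z})$. Given $\eta>0$, Proposition \ref{p:cyclic} therefore shows that for $j$ large enough and all $k$
\[
\nu^{\,j\gcd(k,r)}\,T_{k/r}(n)=\str\big(\theta^kF^n\mid H_r(\A^{(j)})\big)+O(\eta^n).
\]
Hence $T_x$ has an expansion. Let $c_\beta(x)$ be its $\beta$-coefficient. Taking $\eta<|\beta|$, we see that $\nu^{\,j\gcd(k,r)}c_\beta(k/r)$ is the supertrace of $\theta^k$ on the generalized $\beta$-eigenspace of $F$. As a function of $k\in\Z/re$, it is a virtual character.

The function $\chi(k)=\nu^{\gcd(k,r)}$ is the character of cyclic permutation on $(\CC^\nu)^{\otimes r}$. It satisfies $\prod_{g\mid r}(\chi-\nu^g)=0$, so $1/\chi\in\Z[1/\nu][\chi]$. Therefore $c_\beta$ is a $\Z[1/\nu]$-linear combination of characters on $\frac1r\Z/e\Z$. These subgroups exhaust $\Omega$. By Step 1 and Lemma \ref{l:rigid}, each $c_\beta$ is constant. So
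\begin{equation}\label{e:small}
T_x(n)-T_0(n)=O(\eta^n)\quad\text{for every }\eta>0.
\end{equation}

\emph{Step 3: passage to all $n$.} The polynomial $1-\prod_i(1-t/a_i(nb))$ vanishes at $0$ and equals $1$ at each nonzero eigenvalue of $\A_{\phi_{x,n}}$. Hence $T_x(n)\prod_ia_i(nb)$ is a linear combination of the traces $\tr((\A_\phi)^g\xi)$ for $1\leq g\leq s$, with exponential sums as coefficients. These traces are themselves exponential sums in $n$, by Proposition \ref{p:cyclic} with $(k,r)=(ga,gb)$. It follows that
\[
\big(T_x(n)-T_0(n)\big)\prod_ia_i(nb)\,a_i(n)
\]
is an exponential sum. By (\ref{e:small}) it is identically zero. The product never vanishes, so $T_x(n)=T_0(n)$ for all $n\geq1$. \qed

\section{Automorphic preliminaries}\label{s:auto}

\subsection{Parameters and the spectrum}\label{s:facts}
We use the following results. Here $M$ is any split connected reductive group.

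(F1) A cuspidal automorphic representation $\Pi$ of $M$, unramified on $U_n$, has a parameter $\sigma$ with values in $\widehat M$ that gives its Satake parameters at all points of $U_n$ \cite{LaV}. An unramified twist reduces this to central characters of finite order.

(F2) The map $\pi\mapsto\sigma_\pi$ is intrinsic to the local field, so it commutes with automorphisms of that field. For $\Pi$ and $\sigma$ as in (F1) and every place $v$, the semisimplification of $\sigma$ at $v$ is $\sigma_{\Pi_v}$ \cite{GL}. The map is given by class field theory for tori. It is compatible with character twists, with normalized parabolic induction, and with restriction to the derived group. See \cite[Theorem I.9.6]{FS} for these properties, and \cite{LH} for the agreement of the two local constructions.

(F3) An irreducible lisse Weil sheaf on $U_n$ has a constant twist whose determinant has finite order. This twist is pure of weight $0$, and its Frobenius characteristic polynomials have coefficients in one number field \cite[Th\'eor\`eme VII.6]{LaL}. The geometric monodromy group of a semisimple lisse Weil sheaf has semisimple identity component \cite[1.3.9]{Del}.

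(F4) The orthogonal complement of $\C_n$ in $L^2(\Bun_D(\F_{q^n}))$ is a direct integral of systems of Hecke eigenvalues that occur in representations induced from cuspidal representations of proper Levi subgroups \cite[Chapter VI]{MW}. By the Iwasawa decomposition, these cuspidal representations also have level $D$.

(F5) There is an open substack of $\Bun_D$ of finite type, defined by a bound on the Harder--Narasimhan type, which supports $\C_n$ for every $n$ \cite{Ha}. The bound comes from the vanishing of coherent cohomology, and it depends only on $G$, the genus and $\deg D$. For a large multiple $D'$ of $D$, the preimage $Z\subset\Bun_{D'}$ of this substack is a quasi-projective variety \cite[\S3]{Va}.

By (F1), each system of eigenvalues in $\C_n$ or in (F4) has a parameter. We call these the \emph{spectral parameters} over $\F_{q^n}$. Those in (F4) factor through a proper Levi subgroup of $\hG$, so they are not elliptic.

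\subsection{A uniform bound for ramification}
Bounds on the ramification of $\sigma_\pi$ are also discussed in \cite{GL}. We need one that is independent of the residue field, and we deduce it from (F2).

\begin{prop}\label{p:slopes}
Let $L=\F_{q^n}((t))$, and let $\pi$ be an irreducible representation of $M(L)$ with a nonzero vector fixed by the principal congruence subgroup $J$ of level $h\geq1$. For any representation $V$ of $\widehat M$, the slopes of $V\circ\sigma_\pi$ are bounded in terms of $p$, $h$ and $\dim V$.
\end{prop}

\begin{proof}
For $k\geq h$ let $\alpha_k$ be the automorphism $t\mapsto t+t^{k+1}$ of $L$. It acts trivially on $M(\mathcal O_L)/J$. It multiplies $\lambda(t)$ by $\lambda(1+t^k)\in J$, for every cocharacter $\lambda$. By the Cartan decomposition it fixes every double coset of $J$. So $\alpha_k$ fixes the class of $\pi$, and by (F2) it fixes the class of $\sigma_\pi$.

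Let $s>0$ be the largest slope of $V\circ\sigma_\pi$, let $W$ be the part of slope $s$, and let $d=\dim W$. A nonzero differential $\omega$ defines an additive character $\psi_\omega$ by taking residues. By Deligne and Henniart \cite[Th\'eor\`eme 4.6]{DH}, there is $f_\omega\in L^\times$ such that
\[
\varepsilon(W\otimes\chi,\psi_\omega)=\chi(f_\omega)^{-1}\,\varepsilon(W,\psi_\omega)
\]
for all characters $\chi$ of slope less than $s/2$. This determines $f_\omega$ modulo $1+t^{\lceil s/2\rceil}\mathcal O_L$. Replacing $\omega$ by $a\omega$ multiplies $f_\omega$ by $a^{-d}$. So the class of $f_\omega\,\omega^{\otimes d}$ depends only on $W$, and it is fixed by the $\alpha_k$. Writing $f_{dt}=t^vu(t)$ with $u$ a unit, we obtain
\begin{equation}\label{e:diff}
(1+t^k)^v\,\big(1+(k+1)t^k\big)^d\,\frac{u(t+t^{k+1})}{u(t)}\equiv1\pmod{t^{\lceil s/2\rceil}}\qquad(k\geq h).
\end{equation}

Suppose that $s$ is unbounded along a sequence of examples. We may take $d$ constant. Pass to an ultraproduct of the residue fields, and to the $p$-adic limit of $v$ along the ultrafilter. We get a perfect field $k_0$ of characteristic $p$, an element $v\in\Z_p$ and a unit $u\in k_0[[t]]^\times$ for which (\ref{e:diff}) is an equality for every $k\geq h$. Reducing modulo $t^{2k}$ gives
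\[
v+(k+1)d+tu'/u\equiv0\pmod{t^k}.
\]
As $k$ varies, this forces $p\mid d$, $p\mid v$ and $u'=0$. Taking $p$-th roots, we find that the same equalities hold for $(v/p,d/p,u^{1/p})$. Since $d\geq1$, this cannot continue indefinitely.
\end{proof}

\subsection{Averaging operators}\label{s:averaging}
Let $\E$ be a lisse Weil sheaf on $U$ and $V$ a representation of $\hG$. Through the Satake isomorphism, the Euler product
\[
\Lambda_n(\E,V)=\prod_{x\in|U_n|}\det\big(1-t^{\deg x}\Fr_x\otimes s_x\mid\E_x\otimes V\big)^{-1}
\]
is a power series in $t$ whose coefficients are Hecke operators. Here $s_x\in\hG$ is the Satake variable at $x$. On a system of eigenvalues with parameter $\sigma'$, it takes the value
\begin{equation}\label{e:L}
\prod_j(1-\alpha_jt)\Big/\prod_i(1-\beta_it),
\end{equation}
where the $\alpha_j$ and the $\beta_i$ are the Frobenius eigenvalues on $H^1_c(\overline U,\E\otimes V_{\sigma'})$ and on $H^2_c(\overline U,\E\otimes V_{\sigma'})$. By Proposition \ref{p:slopes} and the Grothendieck--Ogg--Shafarevich formula, \emph{the number of factors in (\ref{e:L}) is bounded independently of $n$ and of the spectral parameter $\sigma'$}.

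Call a sequence of Hecke operators $(A_n)_{n\geq1}$ \emph{geometric} if it is given by a fixed integer polynomial in $q^{\pm n}$ and finitely many coefficients of such series. Let $Z$ be as in (F5) and put $K'=\operatorname{Res}_{D'/\F_q}G$. The kernel $R$ of $K'\to K$ is connected and unipotent. We regard $\C_n$ as a subspace of $\Fun(Z^{F^n})$.

\begin{lem}\label{l:geometric}
Let $(A_n)$ be geometric, and suppose that each $A_n$ vanishes on the orthogonal complement of $\C_n$. Then there is a $K'$-equivariant kernel $\A$ on $Z\times Z$ such that $\A_n$ equals $A_n$ on $\C_n$ and vanishes on the orthogonal complement of $\C_n$ in $\Fun(Z^{F^n})$. Its entries lie in the field generated by $q^{1/2}$ and the coefficients of the Frobenius characteristic polynomials of the sheaves $\E$ involved.
\end{lem}

\begin{proof}
The coefficient of $t^k$ in $\Lambda_n(\E,V)$ comes from an averaging functor, as in \cite{FGV}. We recall the construction. Consider the Hecke stack of modifications along an effective divisor of degree $k$ in $U$. Its pullback to $U^k$ carries the $S_k$-equivariant complex $\mathcal S_{V^{\boxtimes k}}\otimes\E^{\boxtimes k}$, where $\mathcal S$ denotes the Satake sheaf \cite{MV}. We shift the Satake sheaves so that their stalks lie in even degrees. With the usual Tate twist, their trace functions are then the inverse Satake transforms of characters, and their commutativity constraint has no signs.

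Push forward along the quotient by $S_k$ and take invariants. By fusion, the resulting complex restricts over a divisor $\sum k_xx$ to the product of the Satake sheaves of $\operatorname{Sym}^{k_x}(\E_x\otimes V)$. Its direct image with compact supports on $\Bun_D\times\Bun_D$ therefore gives the coefficient of $t^k$ over every $\F_{q^n}$.

Products of coefficients are obtained from iterated Hecke stacks. All these constructions are $K$-equivariant, since the modifications avoid $D$. Thus one equivariant complex on $\Bun_D\times\Bun_D$ gives all the $A_n$. Pull it back to $Z\times Z$, rescale its Weil structure by $q^{-\dim R}$, and take cohomology sheaves. The operator obtained is $A_n$ composed with averaging over $R^{F^n}$ and compressed to $Z^{F^n}$. It has the stated properties by (F5).
\end{proof}

\section{Isolating a parameter}\label{s:isolate}
Fix an elliptic parameter $\sigma$ over $\F_q$. An $L$-function without poles is a polynomial, so its high coefficients detect poles. This is the principle behind the vanishing conjecture of \cite{FGV}, and we use a determinantal version of it. The resulting operator plays the role of Beilinson's spectral projector (see \cite{AGKRRV}), but it is given by a constructible sheaf.

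\subsection{A determinant formula}
For a power series $\Lambda=\sum\Lambda_jt^j$, put $\Delta_{k,d}(\Lambda)=\det(\Lambda_{k-i+j})_{1\leq i,j\leq d}$, with $\Delta_{k,0}=1$. The following is a case of the factorization formula of Berele and Regev \cite{BR}.

\begin{lem}\label{l:det}
Let $\Lambda=\prod_{j=1}^h(1-\alpha_jt)/\prod_{i=1}^{d'}(1-\beta_it)$ with $\beta_i\neq0$, and let $k>h+d$. If $d'<d$, then $\Delta_{k,d}(\Lambda)=0$. If $d'=d$, then
\[
\Delta_{k,d}(\Lambda)=\prod_i\beta_i^k\cdot\prod_{i,j}(1-\alpha_j/\beta_i).
\]
\end{lem}

\begin{proof}
For $d'=d$ both sides are polynomials in the $\alpha_j$ and $\beta_i$, so we may take the $\beta_i$ distinct. In the range that occurs, partial fractions give $\Lambda_s=\sum_ic_i\beta_i^s$ with
\[
c_i=\prod_j(1-\alpha_j/\beta_i)\Big/\prod_{i'\neq i}(1-\beta_{i'}/\beta_i).
\]
The determinant is then $\prod_ic_i\beta_i^k$ times the Vandermonde determinants in the $\beta_i$ and in the $\beta_i^{-1}$. Their product cancels the denominators. Setting some $\beta_i$ equal to $0$ gives the case $d'<d$.
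\end{proof}

\subsection{Certain Frobenius eigenvalues are roots of unity}
Choose a finite set $\mathcal R$ of representations of $\hG$ that generates the representation ring and contains $\hg$ and a faithful representation. Let $\mathcal T$ be the finite set of irreducible constituents on $\overline U$ of the $V_\sigma$, for $V\in\mathcal R$. The Frobenius permutes $\mathcal T$.

For each orbit $O$, give one member a Weil structure over $\F_{q^{|O|}}$ with determinant of finite order, and let $\E_O$ be its direct image on $U$. By (F3), $\E_O$ is pure of weight $0$. It is the direct sum of the $\tau\in O$ over $\F_{q^{|O|}}$, so each $\tau$ acquires a Weil structure.

Put $d(V,O)=\dim\Hom_{\overline U}(\E_O,V_\sigma)$. Let $\Sigma_n$ be the set of parameters $\sigma'$ over $\F_{q^n}$ such that
\begin{equation}\label{e:sigma}
\dim\Hom_{\overline U}(\E_O,V_{\sigma'})\geq d(V,O)\quad\text{for all $O$ and all $V\in\mathcal R$}.
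\end{equation}
The members of an orbit have equal ranks. Comparing ranks, we see that for $\sigma'\in\Sigma_n$ all the inequalities (\ref{e:sigma}) are equalities, and that all geometric constituents of these $V_{\sigma'}$ lie in $\mathcal T$.

\begin{lem}\label{l:roots}
There is an integer $\kappa\geq1$, divisible by every $|O|$, with the following property. For every $n$, every elliptic $\sigma'\in\Sigma_n$ and every $V\in\mathcal R$, the Weil sheaf $V_{\sigma'}$ on $U_{n\kappa}$ is a direct sum of members of $\mathcal T$ with their chosen Weil structures.
\end{lem}

\begin{proof}
Let $H_0$ be the geometric monodromy group of $\bigoplus\E_O$. Since $\mathcal R$ contains a faithful representation, $\sigma'$ is given on $\pi_1(\overline U)$ by a homomorphism $\rho:H_0\to\hG$. The identity component of $H_0$ is semisimple, so there are finitely many such $\rho$ up to conjugacy.

Let $H=\rho(H_0)$, and let $w$ be an element of degree one in the Weil group of $U_n$. Since $\sigma'$ is semisimple and elliptic, it has no invariants in $\hg/\operatorname{Lie}H$. Hence the image of $\sigma'(w)$ in $N_{\hG}(H)/H$ has finite centralizer. An algebraic group has finitely many conjugacy classes of such elements, because these classes are open. Each such element has finite order, because it lies in its own centralizer. So there is a fixed integer $b$, divisible by every $|O|$, such that $\sigma'(w^b)=\rho(h)$ for some $h\in H_0$.

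On the isotypic component $\tau\otimes\Hom_{\overline U}(\tau,V_{\sigma'})$, the element $w^b$ acts both as $\tau(w^b)\otimes u$, where $u$ is the Frobenius on the multiplicity space, and as $\tau(h)\otimes1$. Thus $u$ is a scalar and $u^{\rank\tau}=\det\tau(h)/\det\tau(w^b)$. This is a root of unity of bounded order, and a suitable multiple $\kappa$ of $b$ has the required property.
\end{proof}

The lemma applies to $\sigma$ itself, so (F3) gives a number field containing the coefficients of the Frobenius characteristic polynomials of the $V_\sigma$, for $V\in\mathcal R$. Together with Deligne's bound on weights \cite[3.3.4]{Del}, it also has the following consequence.

\begin{rk}\label{r:eigen}
Let $\sigma'\in\Sigma_n$ be elliptic. Let $\mathcal F_1$ and $\mathcal F_2$ be among $\Ql$, $\E_O$, $V_\sigma$ and $V_{\sigma'}$, with $V\in\mathcal R$. Divide the Frobenius eigenvalues on $H^*_c(\overline U,\mathcal F_1^\vee\otimes\mathcal F_2)$ by $q^n$. In degree $2$ we obtain $\kappa$-th roots of unity. In degree $1$ we obtain boundedly many numbers $\zeta\lambda^n$, where $\zeta^\kappa=1$ and $\lambda$ lies in a fixed finite set with $0<|\lambda|\leq q^{-1/2}$.
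\end{rk}

\subsection{The kernel attached to a parameter}
Let $d_0$ be the dimension of the invariants of $\hg_\sigma$ on $\overline U$. Choose a multiple $k$ of $\kappa$ so large that Lemma \ref{l:det} applies to each series below, for all $n$ and all spectral parameters. This is possible by \S\ref{s:averaging}. Define the geometric sequence
\[
A_n=q^{-nkd_0}\Delta_{k,d_0}\big((1-q^nt)\Lambda_n(\Ql,\hg)\big)\cdot\prod_{V\in\mathcal R}\prod_Oq^{-nkd(V,O)}\Delta_{k,d(V,O)}\big(\Lambda_n(\E_O^\vee,V)\big).
\]

\begin{prop}\label{p:A}
The eigenvalue of $A_n$ at a spectral parameter $\sigma'$ is nonzero if and only if $\sigma'$ is elliptic and lies in $\Sigma_n$. The n, it is the value at $n$ of one of finitely many nowhere vanishing exponential sums, independent of $n$. Each of these has the form $c+O(q^{-n/2})$ with $c$ a nonzero algebraic integer. If $\sigma$ is geometrically elliptic, then $c=1$.
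\end{prop}

\begin{proof}
The left side of (\ref{e:sigma}) is $\dim H^2_c(\overline U,\E_O^\vee\otimes V_{\sigma'})$. If $\sigma'\notin\Sigma_n$, then one of the factors indexed by $(V,O)$ vanishes, by (\ref{e:L}) and Lemma \ref{l:det}.

If $\sigma'\in\Sigma_n$, every factor falls under the case $d'=d$ of that lemma. The first factor contains $\prod_i(1-q^n/\beta_i)$, where the $\beta_i$ are the eigenvalues on $H^2_c(\overline U,\hg_{\sigma'})$. This product vanishes exactly when $\sigma'$ is not elliptic.

If $\sigma'\in\Sigma_n$ is elliptic, then $\beta_i^k=q^{nk}$ in every factor, by Remark \ref{r:eigen}. The eigenvalue is therefore
\[
\prod_{i=1}^{d_0}(1-\zeta_i)\cdot\prod_j(1-\zeta'_j\lambda_j^n).
\]
Here the number of factors is bounded, $\zeta_i\neq1$ and $\zeta'_j$ are $\kappa$-th roots of unity, and the $\lambda_j$ are as in Remark \ref{r:eigen}. Finally, $d_0=0$ when $\sigma$ is geometrically elliptic.
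\end{proof}

By (F4), $A_n$ vanishes on the orthogonal complement of $\C_n$. Lemma \ref{l:geometric} gives a kernel $\A$, and $\V_n$ is the sum of the eigenspaces in $\C_n$ with elliptic parameter in $\Sigma_n$. This kernel satisfies the hypotheses of Theorem \ref{t:kernel}. Indeed, (a) follows from (F3) and (b) from the proposition. For (c) we take $f$ to be, up to sign, the product of the minimal polynomials of the numbers $c$.

\section{Completion of the proofs}\label{s:complete}

\subsection{Proof of Theorem \ref{t:main}}
\emph{Part (ii).} Here we can take $f=1-t$, so $\nu=1$. The map $K'\to K$ is surjective on points over finite fields and compatible with norm maps. Theorem \ref{t:kernel} therefore gives $\tr(\delta F\mid\V_m)=\tr(N_m(\delta)\mid\V_1)$ for all $m$ and all $\delta\in K^{F^m}$.

Decompose $\V_m$ according to the isomorphism classes of the $V_{\sigma'}$ on $\overline U$. The operator $\delta F$ permutes the summands, and only $F$-stable classes contribute to its trace. For such a class, the multiplicities of the $\tau\in\mathcal T$ are constant along each orbit. By the equalities in (\ref{e:sigma}) they agree with those for $\sigma$. As $\mathcal R$ generates the representation ring, the only contributing summand is $\C_m[\sigma]$. The same argument shows that $\V_1=\C_1[\sigma]$.

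\emph{Part (i).} The geometric monodromy group of $\sigma$ is normal in $\hG$ with abelian quotient, so it equals $\hG$. Let $\sigma'$ be a form of $\sigma$ over $\F_{q^n}$. Using a faithful representation, we see that $\sigma'=\vartheta\circ\sigma$ on $\pi_1(\overline U)$ for an automorphism $\vartheta$ of $\hG$. This automorphism fixes all characters, so it is inner. After conjugation we therefore have $\sigma'=z^{\deg}\cdot\sigma|_{U_n}$ for some $z$ in the centre $Z(\hG)$. Different $z$ give different systems of eigenvalues, since $V_\sigma$ is geometrically irreducible for irreducible $V$.

View $z$ as a character of $\pi_1(G)$ and compose it with the degree map $\Bun_D\to\pi_1(G)$. Multiplication by this function preserves cusp forms and commutes with $K^{F^n}$ and $F$. It multiplies the Satake parameter at $x$ by $z^{\pm\deg x}$. Hence $\C_n[\sigma]$ is equivariantly isomorphic to the sum of $|Z(\hG)|$ copies of $\C_n(\sigma)$. Now (i) follows from (ii). Taking $\delta=1$ gives $\dim\C_m(\sigma)\geq\dim\C_1(\sigma)$, which is the assertion about base change.

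\emph{Part (iii).} We separate $\sigma|_{U_n}$ from the other elliptic members of $\Sigma_n$. For $V\in\mathcal R$ and $j\geq1$ there is a geometric sequence $P_n(V,j)$ whose eigenvalue at $\sigma'$ is
\[
q^{-nj}\sum_{x\in U(\F_{q^{nj}})}\tr\big(\Fr_x\mid(V_{\sigma'}-V_\sigma)^\vee\otimes(V_{\sigma'}-V_\sigma)\big).
\]
To see this, expand the tensor product into four terms and apply Newton's identities to the corresponding series $\Lambda_n$. Put
\[
B_n=\sum_{V\in\mathcal R}\ \sum_{j=j_0+1}^{j_0+\kappa}P_n(V,j),
\]
with $j_0$ to be chosen.

Let $\sigma'\in\Sigma_n$ be elliptic. If $V_{\sigma'}\cong V_\sigma$ on $U_n$ for all $V\in\mathcal R$, then the eigenvalue of $B_n$ is $0$. Otherwise we compute it by the trace formula and Remark \ref{r:eigen}. Summing over $j$ picks out Frobenius invariants in degree $2$. So this degree contributes $\kappa$ times the sum of the squares of the multiplicities of the irreducible Weil sheaves in the virtual sheaves $V_{\sigma'}-V_\sigma$. This is a bounded positive integer. Degree $1$ contributes terms $\pm\zeta\lambda^{nj}$, whose number is bounded independently of $j_0$. Choose $j_0$ so that their total absolute value is less than $1$ for every $n\geq1$.

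The sequence $A_nB_n$ now also defines a kernel satisfying the hypotheses of Theorem \ref{t:kernel}. Let $\V'_n$ be its associated spaces. Let $\nu$ be the product of $\kappa$ and the integers $f(0)$ attached to the two kernels. If $m$ is prime to $\nu$, then $\sigma|_{U_m}$ is elliptic, because Frobenius acts on the geometric invariants of $\hg_\sigma$ by $\kappa$-th roots of unity different from $1$. Hence $\V_m=\V'_m\oplus\C_m(\sigma)$, and likewise for $m=1$. Subtracting the two identities given by Theorem \ref{t:kernel} for $\delta=1$ proves (iii). \qed

\subsection{Globalization with dense image}
The next argument follows the method of Poincar\'e series and purity used in \cite{GHS} and \cite{BFHKT}. We give it in full to show that no condition on $p$ is needed.

\begin{prop}\label{p:global}
Let $\pi$ be a supercuspidal representation of $G(\F_q((t)))$. Then $\pi$ is the component at $v_0=(t)$ of a cuspidal representation of $G$ over $\F_q(t)$ whose parameter has Zariski dense image.
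\end{prop}

\begin{proof}
Choose three further places $v_1,v_2,v_3$ and a split maximal torus $T$. Choose $a$ so that the roots of $\hG$ restrict to distinct nontrivial characters of $\hT[p^a]$. The principal units at $v_1$ surject onto $\hT[p^a]$. Such a surjection defines a character $\chi$ of $T(\mathcal O_{v_1})$ with trivial stabilizer in the Weyl group.

Consider the cuspidal $\Pi$ with the following properties: $\Pi_{v_0}\cong\pi$, the component $\Pi_{v_1}$ lies in the principal series Bernstein component of $\chi$, and $\Pi_{v_2}$ has an Iwahori fixed vector. Let $\mathfrak Z$ be the centre of the Iwahori--Hecke algebra at $v_2$, and let $Y$ be the closure of the set of characters of $\mathfrak Z$ on these $\Pi_{v_2}$. It is compact, by unitarity. We claim that $Y$ contains the character $s_0$ of the Steinberg representation.

Take a compactly supported smooth function $\varphi=\bigotimes\varphi_v$ on the adelic group. Let $\varphi_{v_0}$ be a nonzero matrix coefficient of $\pi$, let $\varphi_{v_1}\neq0$ lie in the chosen Bernstein component, and let $\varphi_{v_2}$ be any right Iwahori invariant function. The Poincar\'e series of $\varphi$ is cuspidal and lies in a sum of such $\Pi$. Given $z\in\mathfrak Z$, take $\varphi_{v_3}$ to be the characteristic function of a sufficiently small open subgroup. Then the Poincar\'e series of $\varphi$ and of $z\varphi$ have the same $L^2$-norms as $\varphi$ and $z\varphi$. It follows that
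\[
\|z\varphi_{v_2}\|\leq\sup\nolimits_Y|z|\cdot\|\varphi_{v_2}\|.
\]
The Steinberg representation is square integrable, so $|z(s_0)|\leq\sup_Y|z|$. As an algebra of functions on $Y\cup\{s_0\}$, $\mathfrak Z$ separates points and is closed under complex conjugation. The claim follows from the Stone--Weierstrass theorem.

Choose $\Pi$ whose character of $\mathfrak Z$ is close to $s_0$, and let $\sigma$ be its parameter. The unitary representation $\Pi_{v_1}$ has cuspidal support $(T,\tilde\chi)$, where $\tilde\chi$ extends $\chi$. The Hermitian dual of $\tilde\chi$ is a Weyl conjugate of $\tilde\chi$, and it also extends $\chi$. So it equals $\tilde\chi$, which means that $\tilde\chi$ is unitary. By (F3), each irreducible constituent of $\hg_\sigma$ is pure of some real weight. By (F2), its determinant is unitary at $v_1$. Hence $\hg_\sigma$ is pure of weight $0$.

Let $N\in\hg$ be the monodromy operator at $v_2$. By \cite[1.8.4]{Del}, the Frobenius weights on $\hg_\sigma$ at $v_2$ are the weights of an $\mathfrak{sl}_2$-triple through $N$. They are integers, and by (F2) they are close to the weights defined by $s_0$, which are those of a principal $\mathfrak{sl}_2$. So the two multisets of weights coincide, and $N$ is regular.

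The geometric monodromy group of $\sigma$ has semisimple Lie algebra $\mathfrak h$, which contains $N$. By (F2) applied to wild inertia at $v_1$, we may assume that this group contains $\hT[p^a]$. Then $\mathfrak h$ is spanned by root spaces and a subspace of $\operatorname{Lie}\hT$. Conjugating within the monodromy group, we may put $N$ in the span of the root spaces of $\mathfrak h$ that are positive for $\hG$. Since $N$ is regular, it has a nonzero component in every simple root space. So $\mathfrak h$ contains all simple root spaces and their opposites, and $\mathfrak h=\hg$.
\end{proof}

\subsection{Proof of Theorem \ref{t:local}}
First suppose that $H$ is semisimple and $\pi$ is supercuspidal. Choose $\Pi$ and $\sigma$ as in Proposition \ref{p:global}, and let $m=[L':L]$. Theorem \ref{t:main}(i) gives a cuspidal representation $\Pi'$ over $\F_{q^m}(t)$ whose Satake parameters are those of $\sigma|_{U_m}$. By the description of forms in the proof of that statement, any parameter of $\Pi'$ is conjugate to $\sigma|_{U_m}$. The completion at the unique place over $v_0$ is $L'$. By (F2), the component of $\Pi'$ at this place is the required $\pi'$.

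In general, compatibility with parabolic induction allows us to replace $H$ by a Levi subgroup and to assume that $\pi$ is supercuspidal. Let $\pi_0$ be an irreducible constituent of its restriction to $H_{\mathrm{der}}(L)$, and let $\pi_0'$ be a base change of $\pi_0$, given by the first case. Choose an irreducible representation $\pi''$ of $H(L')$ whose restriction contains $\pi_0'$. By (F2), after conjugation $\sigma_{\pi''}$ and the restriction of $\sigma_\pi$ agree modulo $Z(\widehat H)^\circ$. This torus is dual to $H/H_{\mathrm{der}}$, so their ratio is the parameter of a character of $H(L')$. Twisting $\pi''$ by this character gives $\pi'$. \qed

\begin{thebibliography}{AGKRRV}
\small
\bibitem[AGKRRV]{AGKRRV} D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, \emph{The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.
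\bibitem[BR]{BR} A. Berele, A. Regev, \emph{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}, Adv. Math. 64 (1987).
\bibitem[BFHKT]{BFHKT} G. B\"ockle, T. Feng, M. Harris, C. Khare, J. Thorne, \emph{Cyclic base change of cuspidal automorphic representations over function fields}, Compos. Math. 160 (2024).
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[DH]{DH} P. Deligne, G. Henniart, \emph{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).
\bibitem[De]{De} T. Deshpande, \emph{Shintani descent for algebraic groups and almost characters of unipotent groups}, Compos. Math. 152 (2016).
\bibitem[Di]{Di} F. Digne, \emph{Descente de Shintani et restriction des scalaires}, J. London Math. Soc. 59 (1999).
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
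\bibitem[Fe]{Fe} T. Feng, \emph{Smith theory and cyclic base change functoriality}, Forum Math. Pi 12 (2024).
\bibitem[FGV]{FGV} E. Frenkel, D. Gaitsgory, K. Vilonen, \emph{On the geometric Langlands conjecture}, J. Amer. Math. Soc. 15 (2002).
\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, preprint (2025).
\bibitem[GHS]{GHS} W. T. Gan, M. Harris, W. Sawin, \emph{Local parameters of supercuspidal representations}, with an appendix by R. Beuzart-Plessis, Forum Math. Pi 12 (2024).
\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.
\bibitem[Ha]{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).
\bibitem[Ko]{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, in Algebra, Arithmetic, and Geometry II, Progr. Math. 270 (2009).
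\bibitem[LL]{LL} J.-P. Labesse, B. Lemaire, \emph{La formule des traces tordue pour les corps de fonctions}, arXiv:2102.02517.
\bibitem[LaL]{LaL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LaV]{LaV} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. 31 (2018).
\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, preprint (2023).
\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).
\bibitem[MW]{MW} C. M\oe glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113 (1995).
\bibitem[ST]{ST} W. Sawin, N. Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. 34 (2021).
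\bibitem[Sh]{Sh} T. Shintani, \emph{Two remarks on irreducible characters of finite general linear groups}, J. Math. Soc. Japan 28 (1976).
\bibitem[Va]{Va} Y. Varshavsky, \emph{Moduli spaces of principal $F$-bundles}, Selecta Math. 10 (2004).
\end{thebibliography}

\end{document}
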